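\documentclass[11pt,a4paper]{article}
\usepackage[left=30mm,right=30mm,top=25mm,bottom=30mm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsthm,amsmath,amssymb,mathpazo}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Cr}{{\rm cr}}
\newcommand{\supp}{{\rm supp}}
\newcommand{\eps}{\varepsilon}

\begin{document}

{\Large\bfseries Uniform bounds for $k$-systems of curves on surfaces}

\vspace{0.5cm}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

{\bf Abstract.}
We prove that, for $k\le|\chi|$, a family of distinct curves or arcs with intersection numbers at most $k$ on a surface of Euler characteristic $\chi$ has at most $(C|\chi|/k)^{(2+o(1))k}$ elements. This determines the logarithm of the maximal size up to a constant factor, uniformly in $k$ and in the topology. We also find the order of the least crossing number of a $1$-system of $m$ simple closed curves in genus $g$, for $m$ up to a constant times $g^2$. This answers a question of Hubard and Parlier in the negative.

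\section{Introduction}

A {\it $k$-system} on a surface is a set of distinct homotopy classes of closed curves, or of arcs, all of whose intersection numbers are at most $k$. The problem of bounding its size goes back to Juvan, Malni\v c and Mohar \cite{JMM}, and reappeared in the work of Pach, Tardos and T\'oth \cite{PTT} on non-homotopic drawings of multigraphs. It has two parameters, $k$ and the Euler characteristic $\chi$, and has been approached from both ends.

When $k$ is fixed and the elements are simple, the size is polynomial in $|\chi|$. Przytycki \cite{Prz} showed that it has order $|\chi|^{k+1}$ for arcs. For curves, Greene \cite{Greene} obtained $O_k(|\chi|^{k+1}\log|\chi|)$, and Aougab and Gaster \cite{AG} removed the logarithm for $k=1$. At the other end, Hubard and Parlier \cite{HP} deduced from their crossing number inequality that any $k$-system has size $\exp(O(\sqrt{k|\chi|}))$. For $k\ge|\chi|$, this matches the planar examples of \cite{PTT}.

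In between, neither type of bound is of the right order. If $k=|\chi|/\log|\chi|$, for instance, the logarithm of $|\chi|^{k+1}$ has order $|\chi|$, and the bound of \cite{HP} gives $|\chi|/\sqrt{\log|\chi|}$. The true order turns out to be $|\chi|\log\log|\chi|/\log|\chi|$. Our main result covers the entire range $k\le|\chi|$ and allows self-intersections.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ with the following property. Let $\Gamma$ be a $k$-system of $m$ curves on an orientable surface of Euler characteristic $\chi<0$, where $1\le k\le|\chi|$. Then
$$
m\le\left(\frac{C|\chi|}{k}\right)^{2k+C\sqrt{k\log(2k)}}.
$$
For a $k$-system of $m$ arcs, $m\le(C|\chi|/k)^{2k+3}$.
\end{theorem}

A bound of this shape was proved by Gir\~ao, Illingworth, Scott and Wood \cite{GISW} for $x$-monotone edges in the plane. A standard construction (Proposition \ref{prop:lower}) gives $k$-systems of size $((|\chi|-8)/2k)^k$ on every surface with $|\chi|\ge8$. So, as $k$ and $|\chi|/k$ tend to infinity, the logarithm of the maximal size lies between $1-o(1)$ and $2+o(1)$ times $k\log(|\chi|/k)$. We do not close this factor of $2$. For closed surfaces we obtain:

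\begin{corollary}\label{cor:closed}
Let $N(g,k)$ be the maximal size of a $k$-system of simple closed curves on a closed surface of genus $g\ge2$. There are absolute constants $c,C>0$ such that, for all $1\le k\le g$,
$$
c\,k\log\frac{2g}{k}\le\log N(g,k)\le C\,k\log\frac{2g}{k}.
$$
\end{corollary}

Theorem \ref{thm:main} cannot follow from a bound on the total number of crossings alone. Indeed, Baader, J\"org and Kosanovi\'c \cite{BJK} constructed $e^{c\sqrt g}$ curves with average intersection number at most $1$. Our proof is instead a Sauer--Shelah argument for decision trees. We arrange the curves in a binary tree according to the turns they make in a triangulation; its branch points play the role of Przytycki's nibs \cite{Prz}. A count in the spirit of Pajor's lemma \cite{Pajor} then finds a large set of places that is shattered by the tree (see \cite{Walker} for other tree versions of that lemma).

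In positive genus, different curves can visit these places in different orders. Prescribing the order would cost a factor $k!$, which is precisely what we need to save. We therefore leave the order free and force crossings by sending two independent random walks down the tree, with a strategy supplied by a fixed point theorem.

Our second result concerns the crossing number $\Cr(\Gamma)$, the total number of intersections in $\Gamma$. On punctured spheres, a bound on pairwise intersections leads to a much stronger crossing lemma \cite{HP24}. Hubard and Parlier asked in \cite{HP24} whether this persists on closed surfaces: does every $1$-system of $m\ge cg$ simple closed curves satisfy $\Cr(\Gamma)\ge c'm^3/g^2$? In fact, nothing is gained beyond their general inequality.

\begin{theorem}\label{thm:sparse}
There is an absolute constant $C$ such that, whenever $Cg\le m\le g^2/C$, the least crossing number of a $1$-system of $m$ simple closed curves on a closed surface of genus $g$ is within a factor $C$ of
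$$
\frac{m^2}{g}\log^2\frac mg.
$$
\end{theorem}

The lower bound is that of \cite{HP}. Without the $1$-system condition, systems of simple curves with this order of crossings were constructed for $m=g^{1+\alpha}$ by Baader, J\"org and Parlier \cite{BJP}. Our examples are in the final section (Section \ref{sec:optimality}).

\section{Preliminaries}

Throughout, $\Sigma$ is a connected orientable surface of genus $g$ with $n$ punctures and $\chi=2-2g-n<0$. A {\it curve} is a free homotopy class of unoriented primitive closed curves, not homotopic to a point or a puncture. An {\it arc} is a non-trivial homotopy class of unoriented paths between punctures. Neither is required to be simple. As in \cite{HP}, the geometric intersection number $i(a,a)$ is twice the self-intersection number of $a$, and a $k$-system satisfies $i(a,b)\le k$ for all $a,b$, including $a=b$. The letters $c$ and $C$ denote positive absolute constants, whose values may change.

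For a complete hyperbolic metric of finite area, curves and arcs have unique geodesic representatives, and these are in minimal position. The number $i(a,b)$ counts the $\pi_1(\Sigma)$-orbits of ordered pairs of crossing lifts $(\tilde a,\tilde b)$. If $n\ge1$, every simple arc is an edge of an ideal triangulation, which has $3|\chi|$ edges.

We use two further results. The first is the crossing number inequality \cite[Theorem 1.2]{HP}: any $m\ge e^6(|\chi|+1)$ distinct curves satisfy
\begin{equation}\label{eq:HP}
\Cr(\Gamma)>\frac{1}{128|\chi|}\left(m\log\frac{m}{e^6(|\chi|+1)}\right)^2.
\end{equation}
The second is the Poincar\'e--Miranda theorem \cite{Kulpa}. Let $f_1,\dots,f_d$ be continuous functions on a box $\prod[0,r_s]$, with $f_s\le0$ on the face $\theta_s=0$ and $f_s\ge0$ on the face $\theta_s=r_s$. Then they have a common zero.

Finally, for $1\le k\le V$ and $d\ge0$,
\begin{equation}\label{eq:binom}
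\sum_{j\le d}\binom Vj\le\left(\frac Vk\right)^d\left(1+\frac kV\right)^V\le e^k\left(\frac Vk\right)^d.
\end{equation}

\section{The proof of a counting theorem for trees}

A {\it gated tree} is a finite rooted tree in which every internal node $u$ has a left child, a right child, a {\it gate} $s(u)\in\{1,\dots,V\}$ and a {\it source} $x(u)\in\mathbb R$. We require that distinct nodes with the same gate have distinct sources. If a leaf $a$ lies below an internal node $u$, then $a$ {\it exits} $u$ either left or right.

A {\it conflict} of two leaves $a,b$, possibly equal, is a pair $(u,u')$ of internal nodes above $a$ and $b$ respectively, with the same gate, such that one of the following holds:
\begin{itemize}
\item $x(u)\le x(u')$, the leaf $a$ exits $u$ right, and $b$ exits $u'$ left;
\item $x(u)\ge x(u')$, the leaf $a$ exits $u$ left, and $b$ exits $u'$ right.
\end{itemize}
One should picture two strands that pass through the same gate and leave in the order opposite to the one in which they arrived. At most one conflict of $a,b$ has $u=u'$.

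\begin{theorem}\label{thm:tree}
If any two leaves of a gated tree have at most $K$ conflicts, then the number of leaves is at most
$$
4^{32K}\sum_{j\le d}\binom Vj,\qquad\text{with } d=2K.
$$
Suppose moreover that each leaf $b$ comes with a set of nodes $Z(b)$, contained in a union of at most $k$ root-to-leaf paths. Suppose that, for all $a,b$, all but at most $k$ of their conflicts $(u,u')$ satisfy $u\in Z(b)$ or $u'\in Z(a)$. Then one may take $d=2k+102\sqrt{k\log(2k)}$.
\end{theorem}

The second statement is needed only for closed curves, which have no natural starting point.

\subsection{Shattered profiles}

For a set of nodes $N$, let $B(N)$ be the set of internal nodes whose left and right subtrees both meet $N$. Let $D(N)$ be the set of nodes of $N$ that have a proper descendant in $N$. The set $N\setminus D(N)$ is an antichain and meets the same subtrees as $N$. An antichain of size $r\ge1$ has $r-1$ branch points, so
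\begin{equation}\label{eq:BD}
|B(N)|+|D(N)|=|N|-1\qquad\text{if }N\neq\emptyset.
\end{equation}

A {\it profile} $w$ assigns to each gate $s$ a finite, possibly empty, word $w_s$ in the letters $B$ and $D$. Its length $|w|$ is the sum of the lengths $|w_s|$, and $\supp(w)$ is the set of gates with non-empty word. For $s\in\supp(w)$, let $w-s$ be the profile obtained by deleting the last letter of $w_s$.

We define sets of nodes $N(w)$ by induction on $|w|$. For the empty profile, $N(w)$ is the set of leaves. Otherwise, $N(w)$ consists of the internal nodes $u$ whose gate $s$ lies in $\supp(w)$ and which satisfy
$$
u\in B(N(w-s))\ \text{ if $w_s$ ends in $B$},\qquad u\in D(N(w-s))\ \text{ if $w_s$ ends in $D$}.
$$
We call $w$ {\it shattered} if $N(w)\neq\emptyset$. Notice that a profile does not record the order in which different gates occur.

\begin{lemma}\label{lem:pajor}
The number of shattered profiles equals the number of leaves.
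\end{lemma}

\begin{proof}
Pairs $(w,u)$ with $|w|=j+1$ and $u\in N(w)$ correspond bijectively to triples $(w',X,u)$ with $|w'|=j$, $X\in\{B,D\}$ and $u\in X(N(w'))$. Here $w$ is obtained from $w'$ by appending $X$ to the word at $s(u)$. By \eqref{eq:BD},
$$
\sum_{|w|=j+1}|N(w)|=\sum_{|w|=j}|N(w)|-\#\{w\text{ shattered}:|w|=j\}.
$$
Each node of $N(w)$, for $w$ non-empty, has a proper descendant in some $N(w-s)$. So the sums vanish for large $j$, and the lemma follows by telescoping.
\end{proof}

\begin{lemma}\label{lem:moves}
Let $u\in N(w)$ be an internal node with gate $s$. One of its two subtrees contains a node of $N(w-s)$. Each of its two subtrees contains a node of $N(w')$, for some $w'$ obtained from $w$ by deleting a non-empty final segment of $w_s$.
\end{lemma}

\begin{proof}
If $w_s$ ends in $B$, both subtrees meet $N(w-s)$. If it ends in $D$, then $u$ has a proper descendant in $N(w-s)$, which gives the first statement. In that case $u$ itself lies in $N(w-s)$, so the second statement follows by induction on $|w|$.
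\end{proof}

\subsection{Two random walks}

Call $(u,w)$ a {\it state} if $u\in N(w)$. For each state with $u$ internal and each of the two sides, fix a next state on that side as in Lemma \ref{lem:moves}. We do this so that on one side, designated the {\it long side}, the next profile is $w-s(u)$.

Starting from a state and choosing a side at each step gives a {\it walk}, which ends at a leaf with the empty profile. The internal nodes of the states it visits are its {\it stops}. The word at $s$ changes only at stops with gate $s$. Hence {\it every walk from $(u,w)$ stops at every gate of $\supp(w)$}, although the order of these gates may depend on the choices made.

For the next two lemmas, fix a shattered profile $w$ and a node $u\in N(w)$. All walks start at $(u,w)$.

\begin{lemma}\label{lem:length}
We have $|w|\le32K$.
\end{lemma}

\begin{proof}
For $s\in\supp(w)$, put $n_s=|w_s|$ and $p_s=1/(2n_s)$. At each stop with gate $s$, let the walk take the long side with probability $1-p_s$, using a fresh coin. As long as it takes the long side, the word at $s$ loses one letter per stop. So, for $j\le n_s$, a $j$-th stop with gate $s$ occurs with probability at least $(1-p_s)^{j-1}\ge1/2$.

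Let $y_L$ and $y_R$ be the expected numbers of stops with gate $s$ at which the long side is left and right, respectively. We have just seen that $y_L+y_R\ge n_s/2$.

Now run two independent walks, and consider two states with gate $s$ and the same long side. Given that the first walk visits one and the second walk visits the other, the two nodes form a conflict of the final leaves with probability at least $p_s(1-p_s)\ge1/(4n_s)$. The expected number of conflicts with gate $s$ is therefore at least
$$
\frac{y_L^2+y_R^2}{4n_s}\ge\frac{(n_s/2)^2}{8n_s}=\frac{n_s}{32}.
$$
Summing over $s$ gives $K\ge|w|/32$.
\end{proof}

\begin{lemma}\label{lem:support}
We have $|\supp(w)|\le d$, for either value of $d$ in Theorem \ref{thm:tree} under the corresponding hypothesis.
\end{lemma}

\begin{proof}
Fix $0\le\eps\le1/2$. For each $s\in\supp(w)$, number the $r_s$ nodes with gate $s$ by increasing source, and choose a threshold $\theta_s\in[0,r_s]$. Consider the following strategy. Suppose the {\it first} stop with gate $s$ is at node number $i$. The walk then {\it intends} to go right with probability
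$$
\min\{1,\max\{0,\theta_s-i+1\}\},
$$
and intends to go left otherwise. It reverses its intention with probability $\eps$, independently. At all other stops it tosses a fair coin.

The probability that the walk intends to go right at its first stop with gate $s$ is a continuous function of all the thresholds. It equals $0$ when $\theta_s=0$ and $1$ when $\theta_s=r_s$. By the Poincar\'e--Miranda theorem, we can choose the thresholds so that all these probabilities equal $1/2$.

Run two independent walks with this strategy, ending at leaves $a$ and $b$. At their first stops with gate $s$, they have different intentions with probability $1/2$. If one intends right at node number $i$ and the other intends left at node number $j$, then $i-1<\theta_s<j$, so $i\le j$. Unless one of them reverses its intention, these two stops form a conflict. Thus the expected number of conflicts between first stops is at least
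\begin{equation}\label{eq:first}
\tfrac12(1-\eps)^2\,|\supp(w)|.
\end{equation}
Taking $\eps=0$ gives $|\supp(w)|\le2K$.

For the second statement, take $\eps=\frac12\sqrt{\log(2k)/k}<\frac12$. At every stop, each side is chosen with probability at most $1-\eps$. So the probability that a walk has a $j$-th stop lying on a given root-to-leaf path is at most $(1-\eps)^{j-1}$. Since $b$ is independent of the first walk, the expected number of stops of the first walk in $Z(b)$ is at most
$$
\sum_{j\ge1}\min\{1,k(1-\eps)^{j-1}\}\le\frac{\log k+2}{\eps}\le6\sqrt{k\log(2k)}.
$$
The same holds with the two walks exchanged. The conflicts counted in \eqref{eq:first} have distinct gates, so each stop occurs in at most one of them. Therefore \eqref{eq:first} is at most $k+12\sqrt{k\log(2k)}$. As $(1-\eps)^{-2}\le1+6\eps\le4$, we get
$$
|\supp(w)|\le2k+12\eps k+96\sqrt{k\log(2k)}=2k+102\sqrt{k\log(2k)}.\qedhere
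$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:tree}]
A profile of length $\ell\ge1$ with given support is described by a word of length $\ell$ cut into non-empty pieces. There are at most $2^\ell2^{\ell-1}$ of these. So at most $4^{32K}$ profiles of length at most $32K$ have any given support. Now apply Lemmas \ref{lem:pajor}, \ref{lem:length} and \ref{lem:support}.
\end{proof}

\section{Two applications: bounding sets of arcs and sets of curves}

\subsection{From geodesics to trees}\label{sec:coding}

Consider a punctured hyperbolic surface with an ideal triangulation. After an oriented geodesic crosses a co-oriented edge $e$ in the positive direction, it does one of three things. It leaves the next triangle by the left side, it ends at the opposite vertex, or it leaves by the right side. We record this using two gates:
\begin{itemize}
\item At the gate $(e,1)$, write ``left'' in the first case. Otherwise write ``right'' and proceed to the gate $(e,2)$.
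\item At the gate $(e,2)$, write ``left'' in the second case and ``right'' in the third.
\end{itemize}
The number of gates is twelve times the absolute value of the Euler characteristic. A portion of a geodesic starting at a positive crossing of a fixed co-oriented edge $e_0$ now has a binary {\it code}. Each prefix of the code determines a path through the triangles and the gate at which the next letter is written.

Given a finite set of codes, none a prefix of another, form their tree of prefixes and suppress the nodes with only one child. The leaves correspond to the codes, and each internal node $u$ is a prefix with a gate, say over the edge $e$.

To define sources, fix a lift $\tilde e$ of each co-oriented edge. Lift the path of $u$ so that the last edge it crosses is $\tilde e$. It then begins by crossing a lift $\tilde e_0$ of $e_0$. Let $x(u)$ be the third vertex of the triangle behind $\tilde e_0$. This point lies in the open boundary interval behind $\tilde e$, which we identify with $\mathbb R$, increasing from left to right for someone crossing $\tilde e$. The gate and the point $x(u)$ determine the path, so we have a gated tree.

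Let $(u,u')$ be a conflict of the codes of $a$ and $b$. It singles out lifts $\tilde a$ and $\tilde b$ through $\tilde e$. Call the conflict {\it genuine} if $u\ne u'$ and the backward endpoints of $\tilde a$ and $\tilde b$ are distinct and in the same order as $x(u)$ and $x(u')$.

\begin{lemma}\label{lem:genuine}
If the codes traverse $a$ and $b$ once, then they have at most $i(a,b)$ genuine conflicts.
\end{lemma}

\begin{proof}
In a genuine conflict, the forward endpoints of $\tilde a$ and $\tilde b$ are in the order opposite to the backward endpoints, so the lifts cross. The edge $\tilde e$ is the last edge that both lifts cross, and the gate is the one at which their letters then differ. So the orbit of $(\tilde a,\tilde b)$ determines $(u,u')$.
\end{proof}

\subsection{Arcs}

Let $\Gamma$ be a $k$-system of $m$ arcs, and fix an ideal triangulation. At most $3|\chi|$ of the arcs are edges. Orient the others, and divide them into at most $6|\chi|$ classes according to the first co-oriented edge $e_0$ that they cross.

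Within a class, the codes of the arcs are distinct and none is a prefix of another. The source of a node is exactly the backward endpoint of the corresponding lifts. So every conflict with $u\neq u'$ is genuine, and Theorem \ref{thm:tree} applies with $K=k+1$ and $V=12|\chi|$. By \eqref{eq:binom},
$$
m\le3|\chi|+6|\chi|\cdot4^{32(k+1)}e^k\left(\frac{12|\chi|}{k}\right)^{2k+2}\le\left(\frac{C|\chi|}{k}\right)^{2k+3}.
$$

\subsection{Curves}

Let $\Gamma$ be a $k$-system of $m$ curves, realized by geodesics. We first need a place from which to read the codes.

\begin{lemma}\label{lem:base}
Suppose $m>3|\chi|$. There are a surface $\Sigma'$, obtained from $\Sigma$ by removing two points, a simple arc $e_0$ on $\Sigma'$, and a $k$-system $\Gamma'$ on $\Sigma'$ such that
$$
|\Gamma'|\ge\frac{m-3|\chi|}{3|\chi|(k+2)}\qquad\text{and}\qquad1\le i(a,e_0)\le k\ \text{ for all }a\in\Gamma'.
$$
\end{lemma}

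\begin{proof}
Let $I\subset\Gamma$ be a maximal set of pairwise disjoint geodesics. At most $3|\chi|/2$ of them are simple. The others fill disjoint essential subsurfaces of negative Euler characteristic, so there are at most $|\chi|$ of them. Thus $|I|\le3|\chi|$.

Each $\alpha\in I$ passes through self-intersection points at most $k$ times. We can therefore cut it into at most $k+2$ embedded segments, whose endpoints lie on no other curve of $\Gamma$. By maximality, every curve outside $I$ crosses one of these segments. Let $e_0$ be a segment crossed by as many such curves as possible, let $\Gamma'$ consist of these curves, and remove the two endpoints of $e_0$.

On $\Sigma'$, the curves of $\Gamma'$ are still distinct, primitive and non-peripheral. The given representatives show that they form a $k$-system and that $i(a,e_0)\le k$. Finally, in the universal cover of $\Sigma$, a lift of $a\in\Gamma'$ separates the endpoints of a lift of $e_0$. So no homotopy avoiding these endpoints makes $a$ disjoint from $e_0$.
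\end{proof}

Give $\Sigma'$ a hyperbolic metric, extend $e_0$ to an ideal triangulation, and co-orient $e_0$. Orient each curve of $\Gamma'$ so that it crosses $e_0$ positively at least once. After losing a factor $k$, we may assume that all the curves have the same number $\nu\le k$ of positive crossings with $e_0$.

For each curve, choose one of these crossings and read its code for one period. Every code ends at its $\nu$-th positive return to $e_0$. So the codes are distinct and none is a prefix of another, and we obtain a gated tree with $V=12(|\chi|+2)\le36|\chi|$.

Let $(u,u')$ be a conflict of $a$ and $b$, and consider the lifted paths of $u$ and $u'$ ending at $\tilde e$. Suppose neither is a final segment of the other. Then the open boundary intervals behind their initial edges are disjoint. Each of these intervals contains both the source and the backward endpoint of the corresponding lift, so the conflict is genuine.

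Suppose instead that the path of $u$ is a final segment of the path of $u'$. Then $u$ is a prefix of the infinite periodic code of $b$, read from one of its $\nu$ positive crossings with $e_0$. This crossing determines the conflict, because $u$ is the longest common prefix of that code and the code of $a$. Hence there are at most $\nu$ such conflicts, and at most $\nu$ with the roles of $a$ and $b$ exchanged.

Define $Z(b)$ to be the set of nodes that are prefixes of one of these $\nu$ infinite codes of $b$. It is contained in a union of $\nu\le k$ root-to-leaf paths. By Lemma \ref{lem:genuine}, both hypotheses of Theorem \ref{thm:tree} hold, with $K=3k$. With $d=2k+102\sqrt{k\log(2k)}$, we conclude that
$$
m\le3|\chi|+3|\chi|\,k(k+2)\cdot4^{96k}e^k\left(\frac{36|\chi|}{k}\right)^{d}\le\left(\frac{C|\chi|}{k}\right)^{d+1}.
$$
This completes the proof of Theorem \ref{thm:main}.

\section{Optimality of the bounds}\label{sec:optimality}

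We give two constructions. The first shows that Theorem \ref{thm:main} has the right form. The second shows that \eqref{eq:HP} has the right order even for $1$-systems.

\subsection{Large $k$-systems}

The following is a version of the examples in \cite{Prz,Greene}, included for completeness.

\begin{proposition}\label{prop:lower}
If $|\chi|\ge8$, then for every $k\ge1$ the surface $\Sigma$ carries a $k$-system of at least $((|\chi|-8)/2k)^k$ simple curves. If $n\ge1$, the same holds for simple arcs.
\end{proposition}

\begin{proof}
View $\Sigma$ as a sphere with $h=g+n\ge|\chi|/2+1$ small holes, each of which is a puncture or is filled by a one-holed torus. Place $q=\lfloor(h-5)/k\rfloor$ holes on each of $k$ meridians. Place the others near the poles, with at least two near each pole.

Choose one of the $q+1$ gaps on each meridian, and join consecutive choices by segments that are straight in longitude and latitude. Two of the resulting simple curves cross at most once in each of the $k$ sectors. They partition the holes differently, with at least two holes on each side, so they are distinct and essential. There are $(q+1)^k\ge((h-5)/k)^k$ of them.

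For arcs, put one puncture on an additional meridian, keeping two holes near each pole, and let all the curves start and end there.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:closed}]
The upper bound is Theorem \ref{thm:main}. For $k\le g/10$, Proposition \ref{prop:lower} gives $N(g,k)\ge(g/2k)^k\ge(2g/k)^{k/2}$. For $g\ge10$ and $g/10<k\le g$, use $N(g,k)\ge N(g,\lfloor g/10\rfloor)$. For $g<10$, use $N(g,k)\ge3$.
\end{proof}

\subsection{Large $1$-systems with few crossings}

In the quadratic $1$-systems of Malestein, Rivin and Theran \cite{MRT}, a curve is specified by two independent choices, arranged so that two curves cross at most once. We use the same mechanism, with one family of edges that preserves the order of strands and one that reverses it. We take many small families of each kind, and join them by random routes in a de Bruijn type network.

\subsubsection{Curves in a network}

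Consider a directed graph in which the incoming edges at each vertex are ordered from left to right, and so are the outgoing edges. These orders thicken the graph to an orientable surface. Directed cycles without repeated vertices are simple closed curves on it. Distinct cycles are essential and non-homotopic, as they have distinct non-zero homology classes modulo $2$.

Call a maximal common path of two distinct cycles, possibly a single vertex, a {\it meeting}. The two curves can be drawn so that they cross only at the meetings which they enter and leave in opposite orders, and once at each of these.

Fix a large integer $w$. The {\it network} has vertices $(j,y)$, with $0\le j\le4w$ and $y\in\{0,1\}^w$. A binary string $p_1\cdots p_{5w}$ defines the path through the vertices $(j,p_{j+1}\cdots p_{j+w})$, and the edges of the network are those used by these paths. Incoming edges are ordered by the discarded bit and outgoing edges by the new bit, with $0$ on the left.

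Two such paths meet along the maximal blocks of at least $w$ consecutive positions where their strings agree. They enter a meeting in the order of the bits just before the block, and leave in the order of the bits just after it. We call a block of $w$ consecutive positions a {\it window}.

Take two copies of the network, and put
$$
M=\left\lfloor\frac{2^w}{200w}\right\rfloor,\qquad R=w^2.
$$
For $X,Y\in\{1,\dots,M\}$, choose the following independently and uniformly at random:
\begin{itemize}
\item strings $a_X,a'_X,b_Y,b'_Y,r_{XY},r'_{XY}\in\{0,1\}^w$;
\item integers $\sigma_X,\sigma'_X,\tau_Y,\tau'_Y\in[0,2^w)$.
\end{itemize}
Write $[t]$ for the $w$-bit expansion of $t$ modulo $2^w$, most significant bit first, and $[t]^*$ for its reverse. Define a path $P(X,Y)$ in the first copy and a path $Q(X,Y)$ in the second by concatenating five blocks:
\begin{align*}
P(X,Y)&=a_X\cdot[\sigma_X+Y]\cdot r_{XY}\cdot[\tau_Y+X]^*\cdot b_Y,\\
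Q(X,Y)&=b'_Y\cdot[\tau'_Y+X]\cdot r'_{XY}\cdot[\sigma'_X-Y]^*\cdot a'_X.
\end{align*}

For each $X$, add edges $e_{X,1},\dots,e_{X,R}$ from $(4w,a'_X)$ in the second copy to $(0,a_X)$ in the first, in increasing order at both ends. For each $Y$, add edges $f_{Y,1},\dots,f_{Y,R}$ from $(4w,b_Y)$ in the first copy to $(0,b'_Y)$ in the second, in increasing order at the tail and decreasing order at the head. If different families share a vertex, order the families arbitrarily there. Our curves are the cycles
$$
\gamma(X,Y,i,j)=e_{X,i}\;P(X,Y)\;f_{Y,j}\;Q(X,Y).
$$

\subsubsection{Removing bad routes}

Two distinct pairs $(X,Y)$ and $(X',Y')$ are {\it compatible} if the relevant one of the following conditions holds:
\begin{enumerate}
\item $X\ne X'$, $Y\ne Y'$, and their paths have at most one meeting in the two networks together.
\item $X=X'$, and the only meetings are at the start of the $P$-paths and the end of the $Q$-paths.
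\item $Y=Y'$, and the only meetings are at the end of the $P$-paths and the start of the $Q$-paths.
\end{enumerate}
A pair $(X,Y)$ is {\it good} if it is compatible with all other pairs, and the four integers $\sigma_X+Y$, $\tau_Y+X$, $\tau'_Y+X$, $\sigma'_X-Y$ lie in $[0,2^w)$.

\begin{lemma}\label{lem:good}
For some outcome of the random choices, at least $M^2/2$ pairs are good, and at most $9M^3$ ordered couples of pairs, equal or not, have paths that meet.
\end{lemma}

\begin{proof}
The two networks have at most $10w$ windows in total. Put $\eta=10wM2^{-w}\le1/20$, and fix $(X,Y)$.

If $X\ne X'$ and $Y\ne Y'$, the bitwise differences of the strings are independent and uniform. Two meetings require agreement on two disjoint windows. So the expected number of incompatible pairs of this type is at most $\eta^2$.

Suppose $X=X'$ and $Y\neq Y'$. The $P$-strings first differ in the second block, and their differences in the last three blocks are independent and uniform. An additional meeting contains a window made of the last $t$ positions of the second block, for some $0\le t<w$, and $w-t$ later positions. Agreement on this window requires $Y'\equiv Y\pmod{2^t}$, which holds for at most $M/2^t$ values $Y'\neq Y$. For each of them, it has probability $2^{t-w}$. So each window contributes at most $M2^{-w}$ in expectation. The same argument applies to the $Q$-strings, read backwards. The expected number of incompatible pairs with $X=X'$ is thus at most $\eta$, and likewise for $Y=Y'$.

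Hence $(X,Y)$ fails to be good with probability at most $\eta^2+2\eta+4M2^{-w}<1/4$. Also, the expected number of ordered couples whose paths meet is at most $2M^3+\eta M^3\le3M^3$. By Markov's inequality, the two conclusions fail with probabilities at most $1/2$ and $1/3$.
\end{proof}

\begin{lemma}\label{lem:one}
The curves $\gamma(X,Y,i,j)$ with $(X,Y)$ good form a $1$-system.
\end{lemma}

\begin{proof}
Compare $\gamma=\gamma(X,Y,i,j)$ with a different curve $\gamma(X',Y',i',j')$. If $X\ne X'$ and $Y\ne Y'$, they have at most one meeting. Otherwise they have one meeting in each network. If they share an $e$-edge or an $f$-edge, these two meetings merge into one. Assume they share no such edge. We check that exactly one of the two meetings is a crossing.

{\it Case $X=X'$ and $Y=Y'$.} The $P$-meeting is entered in the order of $i,i'$ and left in the order of $j,j'$. The $Q$-meeting is entered in the reverse order of $j,j'$ and left in the order of $i,i'$. So exactly one is a crossing.

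{\it Case $X=X'$ and $Y<Y'$.} Since $\sigma'_X-Y>\sigma'_X-Y'$, the curve $\gamma$ enters the $Q$-meeting on the right. Since $\sigma_X+Y<\sigma_X+Y'$, it leaves the $P$-meeting on the left. It leaves the former and enters the latter on the same side, determined by $i,i'$. So it changes side exactly once.

{\it Case $X<X'$ and $Y=Y'$.} The curve $\gamma$ enters the $P$-meeting on the left and leaves the $Q$-meeting on the left. It leaves the former and enters the latter on opposite sides, because the $f$-edges reverse order. Again, exactly one meeting is a crossing.
\end{proof}

\subsubsection{Final estimates}

Our graph has at most $16w2^w+2RM\le h_w$ edges, where $h_w=17w2^w$. By Lemmas \ref{lem:good} and \ref{lem:one}, for all $w$ larger than an absolute constant, its thickening $F_w$ carries a $1$-system with
\begin{equation}\label{eq:block}
\text{at least }\tfrac12(RM)^2\ge c\,h_w^2\text{ curves, and at most }9M^3R^4\le C\,h_w^3\log^2h_w\text{ crossings.}
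\end{equation}

Discard any components of the graph that are trees, and attach a one-holed torus to each boundary component of $F_w$. The total genus is then at most $h_w$, since for each component of $F_w$ the genus plus the number of boundary components is at most the number of edges. By taking connected sums and adding handles inside these tori, we can embed $t$ disjoint copies of $F_w$ in any closed surface of genus at least $th_w$. Every complementary component has positive genus, so the curves remain essential and distinct.

\begin{proof}[Proof of Theorem \ref{thm:sparse}]
The lower bound follows from \eqref{eq:HP} as soon as $m\ge e^8g$.

For the upper bound, let $c$ be the constant in \eqref{eq:block}, and take the least admissible $w$ with $c\,g\,h_w\ge2m$. As $h_{w+1}\le4h_w$, we have $h_w=O(m/g)$. In particular $h_w\le g$, provided the constant in the theorem is large enough. Embed $\lfloor g/h_w\rfloor\ge g/(2h_w)$ copies of $F_w$ in the surface. Together they carry a $1$-system with at least $c\,g\,h_w/2\ge m$ curves, whose crossing number is
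$$
O\left(g\,h_w^2\log^2h_w\right)=O\left(\frac{m^2}{g}\log^2\frac mg\right).
$$
Keeping any $m$ of these curves completes the proof.
\end{proof}

The ratio of this quantity to $m^3/g^2$ tends to $0$ as $m/g\to\infty$, so the question of \cite{HP24} has a negative answer.

\end{document}
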